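\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\M}{{\cal M}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\mathop{\rm Re}}

\begin{document}
\title{\bf Existence and stability of spiral waves in bistable and excitable reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textbf{Abstract}:
When each of two stable states can invade the other, an interface in the plane may advance along one half and retreat along the other. It is then expected to wind up into a spiral. We study two questions:\\
(i) Does a rigidly rotating spiral wave exist on the whole plane?\\
(ii) Is it stable, also against perturbations that move its tip?\\
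We treat two-component systems whose kinetics is strongly attracted to a circle. The flow on the circle is arbitrary, provided that it has a rest point and nonzero circulation. This covers bistable and excitable media. We construct an Archimedean spiral and prove that it emits a diffusively stable wave train. In an exponentially weighted space, the linearized flow about the spiral decays exponentially modulo rotations and translations.
\end{quote}

\section{Introduction}

For a scalar reaction-diffusion equation or a gradient system, the energy decides which way a front moves. Chen and Choi \cite{CC} showed that the FitzHugh-Nagumo system
\[
u_t=u_{xx}+\tfrac1d\,(f(u)-v),\qquad v_t=v_{xx}+u-\gamma v
\]
escapes this rule. For small $d$ and one and the same set of parameters, each of its two stable states invades the other, and a pulse travels as well. They proposed this as a mechanism for pattern formation. The best known pattern which it produces appears in two dimensions. An interface that is half advancing and half retreating turns about the junction of its halves and becomes a spiral. This is well documented in simulations and experiments \cite{CLHL,FRCG,HM}. A broken pulse in an excitable medium behaves in the same way.

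The stability of one-dimensional waves is by now well understood; see for instance \cite{ACRS,CJ}. Much less is known for spirals. They have been constructed for $\lambda$-$\omega$ systems \cite{ABS,KH} and near a Hopf bifurcation \cite{Sc}, and their stability was analyzed formally in \cite{Ha}. Sandstede and Scheel \cite{SS} built a general theory in which the existence of a spiral and its spectral properties enter as hypotheses. The stability theorems that we know concern scalar models with a comparison principle, where the tip is cut out or held fixed \cite{FIM,ON}. Thus the following question remains.

{\em Does a homogeneous reaction-diffusion system in the plane, in particular one whose fronts propagate in both directions, have a spectrally stable spiral wave?}

We answer it for the systems
\begin{equation}\label{RD}
u_t=\Delta u+F_\e(u),\qquad F_\e(u)=\frac1{\e^2}(1-|u|^2)u+G(u).
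\end{equation}
Here $u(x,t)\in{\bf C}=\R^2$, $x\in\R^2$, $G$ is a smooth vector field and $\e>0$ is small. A dot denotes the real scalar product. The flow on the unit circle is given by
\[
g(\varphi)=G(e^{i\varphi})\cdot ie^{i\varphi},\qquad \bar g=\frac1{2\pi}\int_0^{2\pi}g(\varphi)\,d\varphi .
\]
Only two hypotheses are made.

\medskip
\noindent $(H1)$\quad $\bar g>0$.

\noindent $(H2)$\quad $g$ has a zero.
\medskip

\noindent The case $\bar g<0$ reduces to $(H1)$ by complex conjugation. The main examples are the resonantly forced Ginzburg-Landau equations, with $0<\nu_0<\gamma_0$.
\begin{enumerate}
\item[(E1)] $G(u)=i\nu_0u+\gamma_0\bar u$, so that $g=\nu_0-\gamma_0\sin2\varphi$. There are two stable states on the circle. On each of the two arcs joining them, $\varphi_t=\varphi_{xx}+g(\varphi)$ is bistable and has a front \cite{FM}. The two fronts have opposite invaders. This is the standard model \cite{CLHL} for propagation in both directions.
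\item[(E2)] $G(u)=i\nu_0u+\gamma_0$, so that $g=\nu_0-\gamma_0\sin\varphi$. There is one stable state, and it is excitable.
\end{enumerate}

In polar coordinates, a rotating wave $u=U(r,\theta+\omega t)$ satisfies
\begin{equation}\label{rot}
\Delta U-\omega U_\theta+F_\e(U)=0 .
\end{equation}
A wave train $u=U_\infty(\omega t-kx_1)$ has a $2\pi$-periodic profile with
\begin{equation}\label{wt}
k^2U_\infty''-\omega U_\infty'+F_\e(U_\infty)=0 .
\end{equation}

\begin{thm}\label{T1}
Assume $(H1)$ and $(H2)$. For all small $\e$ there exist $\omega,k>0$, a bounded smooth solution $U$ of (\ref{rot}) on $\R^2$, a nonconstant solution $U_\infty$ of (\ref{wt}) and a function $\alpha(r)$ such that
\[
\|U(r,\cdot)-U_\infty(\cdot+\alpha(r))\|_{C^1(S^1)}\to0\quad\mbox{and}\quad\alpha'(r)\to-k\qquad\mbox{as } r\to\infty .
\]
$U$ has exactly one zero, at a distance $O(1/|\log\e|)$ from the origin. As $\e\to0$, $(\omega,k)$ tends to a pair $(\omega_*,k_*)$ of positive numbers that depends only on $g$.
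\end{thm}

Thus $U$ is a one-armed Archimedean spiral. In case (E1), every distant point is taken over by the two stable states in turn, for all time.

Stability has two parts. The first concerns the far field. Perturbations of the wave train of the form $e^{\lambda t+\nu x_1}W(\omega t-kx_1)$ are eigenfunctions of
\[
\A_\nu=(\nu-k\partial_\xi)^2-\omega\partial_\xi+DF_\e(U_\infty)\qquad\mbox{on } L^2(S^1).
\]
Replacing $\nu$ by $\nu+ik$ shifts the spectrum by $i\omega$. A transverse wave number $\ell_\perp$ shifts it by $-\ell_\perp^2$.

\begin{thm}\label{T2}
There is $c>0$ such that, for small $\e$ and real $|\ell|\le k/2$, the spectrum of $\A_{i\ell}$ lies in $\re\lambda\le-c\ell^2$. The only spectrum of $\A_0$ in $\re\lambda>-c$ is the simple eigenvalue $0$. It continues as $\lambda(\nu)=-c_g\nu+O(\nu^2)$, and the group velocity $c_g$ is positive.
\end{thm}

The second part concerns the spiral itself. Let
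\[
L=\Delta-\omega\partial_\theta+DF_\e(U),\qquad X_\kappa=L^2(\R^2,e^{-2\kappa|x|}dx),
\]
and let $N$ be the span of $U_\theta$, $\partial_1U$ and $\partial_2U$. The weight accounts for the outward transport of perturbations. Without it, essential spectrum touches the imaginary axis \cite{SS}.

\begin{thm}\label{T3}
There is $\kappa_0>0$ such that for each $\kappa\in(0,\kappa_0]$ the following holds, with some $\delta>0$, for all small $\e$. The spectrum of $L$ on $X_\kappa$ in $\re\lambda>-\delta$ consists of the algebraically simple eigenvalues $0$ and $\pm i\omega$. The corresponding spectral projection $\Pi$ has range $N$, and
\[
\|e^{tL}(I-\Pi)\|\le C_\e\,e^{-\delta t}\qquad\mbox{for } t\ge0 .
\]
\end{thm}

No symmetry is imposed on $G$ or on the perturbations. Since $X_\kappa$ contains all bounded functions, there is no bounded unstable eigenmode, and in particular no meandering instability. To the best of our knowledge, this is the first proof of spectral stability for an Archimedean spiral of a reaction-diffusion system on the plane. The theorems do not cover the cubic FitzHugh-Nagumo kinetics itself, and we do not treat nonlinear stability.

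The proof rests on two observations. Away from the tip, (\ref{RD}) is close to the scalar equation $\varphi_t=\Delta\varphi+g(\varphi)$, which has a maximum principle. The tip is a Ginzburg-Landau vortex, whose mobility is of order $1/|\log\e|$ \cite{JS,Ne}. It therefore contributes only two critical modes, and the translations account for both.

Several tools are borrowed. The scalar equation was studied on the line in \cite{ER} and on annuli in \cite{ON}, and we use the sliding method \cite{BN}. For the vortex we use its uniqueness \cite{Mi} and nondegeneracy \cite{DFK}; a coercivity estimate related to Lemma \ref{core} appears in \cite{GPS}. The role of the group velocity and of the weights is taken from \cite{SS}. As in \cite{CC}, we impose constraints on the solutions and then show that none of them is active.

Section \ref{s2} treats the scalar equation. Section \ref{s3} introduces the admissible solutions and finds their limits as $\e\to0$, and Section \ref{s4} contains the linear estimates. In Section \ref{s5} a rotating wave is continued from a small disc to the whole plane. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{s6}, and Theorem \ref{T3} in Section \ref{s7}. The Appendix recalls the second variation at the vortex.

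We write $\av{\cdot}$ for the mean over a period in $\xi$, $\theta$ or $t$, and $B_R$ for the disc of radius $R$ about the origin. Unless indicated, constants $c,C>0$ do not depend on $\e$ or $R$. Subsequences are not relabeled.

\section{The phase equation}\label{s2}

Let $\varphi$ be a solution of
\begin{equation}\label{ph}
\varphi_t=\Delta\varphi+g(\varphi)
\end{equation}
with $\varphi_t>0$. Then
\begin{equation}\label{defM}
(\Delta+g'(\varphi)-\partial_t)(p\varphi_t)=\varphi_t\,\M p,\qquad \M p=\Delta p+2\nabla\log\varphi_t\cdot\nabla p-p_t .
\end{equation}
The operator $\M$ has no term of order zero, and $\M(\partial_j\varphi/\varphi_t)=0$. All functions $p$ below are periodic in $t$. The letter $s$ denotes a Cartesian coordinate.

\medskip
\noindent{\em Definition:} A {\em train} is a solution $\varphi=P(\xi)$, $\xi=\omega t-ks$, with $k>0$ and
\begin{equation}\label{P}
k^2P''-\omega P'+g(P)=0,\qquad P'>0,\qquad P(\xi+2\pi)=P(\xi)+2\pi .
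\end{equation}

\begin{lemma}\label{train}
If a train exists, then for each $k>0$ there is exactly one, up to translation. Its frequency satisfies $0<\omega\le\bar g$ and $c_g^0:=d\omega/dk>0$.
\end{lemma}

\begin{proof}
Given two trains with the same $k$, shift $P_1$ until it touches $P_2$ from above. At the contact point (\ref{P}) gives $\omega_1\ge\omega_2$. By symmetry $\omega_1=\omega_2$, and then $P_1\equiv P_2$ by uniqueness for the initial value problem.

The operator $k^2\partial^2-\omega\partial+g'(P)$ on periodic functions annihilates $P'>0$. Hence $0$ is its principal eigenvalue. It is simple, and the adjoint has a null function $P^*>0$. We normalize $m=P^*P'$ by $\av m=1$. By the implicit function theorem the train continues in $k$, and $c_g^0=2k\av{P^*P''}$. Multiplying (\ref{P}) by $P'$ gives $\omega\av{P'^2}=\bar g$, so $0<\omega\le\bar g$. The resulting bounds allow the continuation to all $k>0$. Positivity of $P'$ persists because $P'$ solves a linear equation of second order.

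The equations for $P'$ and $P^*$ show that
\[
k^2(m'-2P^*P'')+\omega m=J
\]
is constant. Its mean gives $kc_g^0=\omega-J$. Dividing by $m$ and taking the mean gives $\omega=J\av{1/m}$. Therefore
\[
kc_g^0=\omega\Big(1-\frac1{\av{1/m}}\Big)\ge0 .
\]
Equality requires $m\equiv1$, hence $P''\equiv0$ and $g$ constant. This is excluded by $(H1)$ and $(H2)$.
\end{proof}

The positive group velocity provides a barrier and a weight.

\begin{lemma}\label{weight}
For each train there are $\kappa_0>0$ and smooth periodic functions $\sigma(\xi)$, $w_1(\xi)$ with the following properties.

\noindent(a) $E=\exp(3\kappa_0(s+\sigma(\xi)))$ satisfies $\M E\le-cE$.

\noindent(b) For $0<\kappa\le\kappa_0$ put $q_\kappa=g'(P)+(\kappa+kw_1')^2+\omega w_1'$. There is a periodic $z>0$ with $-k^2z''-q_\kappa z\ge c_\kappa z$, where $c_\kappa>0$.
\end{lemma}

\begin{proof}
(a) We have $\M s=-2kP''/P'$, so $\av{m\M s}=-c_g^0$. On periodic functions of $\xi$, the range of $\M$ consists of the functions orthogonal to $m$. Thus $\M(s+\sigma)=-c_g^0$ for some periodic $\sigma$, and $\M E=(-3\kappa_0c_g^0+O(\kappa_0^2))E$.

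(b) Let $w_1=\frac12\log(P^*/P')$, so that $\sqrt m=e^{w_1}P'=e^{-w_1}P^*$. Adding the equations for $P'$ and $P^*$, written in terms of $\sqrt m$, gives $(k^2\partial^2+q_0)\sqrt m=0$. So the lowest periodic eigenvalue of $-k^2\partial^2-q_\kappa$ vanishes at $\kappa=0$. Its derivative there is $-2k\av{mw_1'}=c_g^0>0$. Take for $z$ its eigenfunction.
\end{proof}

\noindent{\em Definition:} A {\em line solution} of frequency $\omega>0$ is a solution $\varphi(s,t)$ of (\ref{ph}), $t\in\R$, with $\varphi_s$ bounded and $\varphi(s,t+2\pi/\omega)=\varphi(s,t)+2\pi$. It is defined either for $s\in\R$, or for $s\le s_0$ with $\varphi_s(s_0,t)=0$.

\begin{lemma}\label{line}
Given $\omega_->0$, there is $k_0>0$ such that every line solution with $\omega\ge\omega_-$ satisfies $\inf\varphi_t>0$ and the following.

\noindent(a) If it is defined on $\R$ and $\av{\varphi_s}\le k_0$ for all large $s$, then it is a train.

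\noindent(b) If it is defined on a half-line, then there is a train of frequency $\omega$, with wave number $k$, and $-k\le\av{\varphi_s}\le0$.
\end{lemma}

\begin{proof}
{\em Step 1:} All derivatives of $\varphi$ are bounded, by parabolic estimates. Hence $\varphi(s,t+\tau)\ge\varphi(s,t)$ for all $\tau$ beyond some smallest $\tau_*\ge0$. If $\tau_*>0$, the infimum of the difference is $0$. By the strong maximum principle, a limit of translates of $\varphi$ is then $\tau_*$-periodic in $t$, which is impossible. (On a half-line, first reflect evenly.) So $\varphi_t\ge0$, and the same argument gives $\inf\varphi_t>0$.

\medskip
\noindent{\em Step 2:} Let $Z=\sqrt{g^2+\eta^2}+\eta$. By $(H2)$ we can choose $\eta>0$ with $\int_0^{2\pi}d\varphi/Z=2\pi/\omega_-$. A solution of $\omega_-S'=Z(S)$ satisfies $S(\xi+2\pi)=S(\xi)+2\pi$ and $\omega S'\ge g(S)+\eta$. Choose $k_0$ with $4k_0^2\max|S''|<\eta$.

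Write $\varphi=S(\omega t+n(s,t))$, so that $n$ is periodic in $t$. If $|\ell|\le2k_0$, then $n-\ell s$ has no interior local maximum. Indeed, at such a point (\ref{ph}) would give $\omega S'\le\ell^2S''+g(S)<\eta+g(S)$.

This has two consequences. First, a solution $P(\omega t-ks)$ with real $k$ has $|k|>2k_0$. Second, in cases (a) and (b) the function $\max_t(n-2k_0s)$ is nonincreasing, because $n-2k_0s$ tends to $-\infty$ as $s\to\infty$ or has negative slope at $s_0$. Hence
\begin{equation}\label{lag}
\varphi(s_2,t)-\varphi(s_1,t)\le2k_0(s_2-s_1)+C\qquad\mbox{for } s_1<s_2 .
\end{equation}

\noindent{\em Step 3:} The function $p=\varphi_s/\varphi_t$ is bounded and $\M p=0$. In case (a), translate along a sequence on which $p$ tends to its supremum or its infimum. In the limit $p$ is constant, so the limit is $P(\omega t-ks)$ with $p=-k/\omega$. Now $|k|>2k_0$ and (\ref{lag}) give $k>0$. By Lemma \ref{train}, $k$ is determined by $\omega$. Thus $\sup p=\inf p=-k/\omega$.

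In case (b), $p=0$ at $s_0$, and $p\not\equiv0$ by Step 2. A nonzero extremum of $p$ can only be approached as $s\to-\infty$, and as before it equals $-k/\omega$. Hence $-k\varphi_t/\omega\le\varphi_s\le0$. Take the mean in $t$.
\end{proof}

For a rotating solution $\varphi(x,t)=\Phi(r,\theta+\omega t)$, a {\em limit at infinity} is a local limit, modulo $2\pi$, of $\varphi(x+(r_n,0),t)$ with $r_n\to\infty$.

\medskip
\noindent{\em Definition:} Let $3\le R\le\infty$ and $\omega>0$. A {\em phase spiral} on $B_R$ is a solution $\Phi=\theta+\psi$ of
\begin{equation}\label{Phi}
\Delta\Phi-\omega\Phi_\theta+g(\Phi)=0,
\end{equation}
where $\psi$ is single-valued and lies in $W^{2,p}_{loc}$ for all finite $p$, also at the origin. If $R<\infty$, we require $\Phi_r=0$ on $\partial B_R$. If $R=\infty$, we require that $\nabla\psi$ is bounded and that all limits at infinity are trains $P(\omega t-kx_1)$.

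\medskip
The next three lemmas do not use $(H2)$ when they are applied with $R<\infty$. On a phase spiral, $p$ is understood to be a function of $(r,\theta+\omega t)$.

\begin{lemma}\label{PL}
A phase spiral has $\Phi_\theta>0$. Suppose that $\M p\ge0$ for $r\ge r_1>0$, and that $p_r\le0$ on $\partial B_R$ if $R<\infty$, or $p=O(e^{2\kappa_0r})$ if $R=\infty$. Then the supremum of $p$ over $r\ge r_1$ is attained at $r=r_1$. The same holds, with $s$ in place of $r$, on a train and on a half-line solution.
\end{lemma}

\begin{proof}
The difference $\Phi(r,\theta+\tau)-\Phi(r,\theta)$ solves a linear elliptic equation in $B_R$ and equals $\tau$ at the origin. It is positive for large $\tau$. If $R=\infty$, it is bounded below near infinity by a positive constant as long as $\tau$ stays away from $0$. By the strong maximum principle and the Hopf lemma, $\tau$ can be decreased to $0$. So $\Phi_\theta\ge0$. As $\Phi_\theta$ solves the linearized equation in $B_R$, it is positive.

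With a boundary, the second claim is the usual maximum principle. On a train, apply it to $p-\eta E$ and let $\eta\to0$. On the plane, use $E$ with $s=r$ and $\xi=P^{-1}(\varphi)$. Then $\M E<0$ for $r\ge r_2$, where $r_2>r_1$ is large, so the supremum of $p$ over $r\ge r_2$ is attained at $r_2$. The strong maximum principle on $r_1<r<r_2+1$ finishes the proof.
\end{proof}

\begin{lemma}\label{bounds}
There are $\omega_-,\Lambda_0>0$, depending only on $\|g\|_{C^1}$ and on a positive lower bound for $\bar g$, such that every phase spiral satisfies
\[
2\omega_-\le\omega\le\bar g,\qquad|\nabla\psi|\le\Lambda_0 .
\]
All phase spirals on $\R^2$ have the same frequency $\omega_*$ and wave number $k_*$.
\end{lemma}

\begin{proof}
Multiplying (\ref{Phi}) by $\Phi_\theta$ gives
\begin{equation}\label{flux}
\omega\int_{B_r}\Phi_\theta^2=\pi r^2\bar g+\int_{\partial B_r}\Phi_r\Phi_\theta .
\end{equation}
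Since $\av{\Phi_\theta}=1$, this yields $\omega\le\bar g$ if $R<\infty$. For $R=\infty$ use Lemma \ref{train}.

By monotonicity, $|\psi-\av\psi|\le2\pi$. Also $\Delta\av\psi=\omega-\av{g(\Phi)}$ is bounded. Hence $\psi-\psi(0)$ is bounded on $B_3$. Elliptic estimates and the Harnack inequality give $|\nabla\psi|\le C$ and $\Phi_\theta\ge c$ on $B_2$.

The function $p=|\nabla\Phi|^2/\Phi_\theta^2$ is a sum of squares of solutions of $\M p=0$, so $\M p\ge0$. It is bounded for $r\ge1$, and $p_r=-2/R^3$ on $\partial B_R$. By Lemma \ref{PL}, $|\nabla\Phi|\le C\Phi_\theta$ for $r\ge1$, and thus $|\av{\Phi_r}|\le C$. So $\varphi$ has bounded oscillation on unit parabolic cylinders outside $B_1$. Parabolic estimates give $|\nabla\psi|\le\Lambda_0$.

Now use (\ref{flux}) at $r=\min\{R,r_0\}$, where $r_0=4\Lambda_0/\bar g$. Since $\Phi_\theta\le1+\Lambda_0r$, we obtain $\omega(1+\Lambda_0r_0)\ge\bar g/2$.

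Finally, let $\Phi_1,\Phi_2$ be phase spirals on $\R^2$ with $\omega_1<\omega_2$. Then $k_1<k_2$, so $\Phi_1-\Phi_2\to\infty$ as $r\to\infty$. After a rotation, $\Phi_1$ touches $\Phi_2$ from above. The difference solves a linear equation with the right-hand side $(\omega_1-\omega_2)\partial_\theta\Phi_2<0$. This contradicts the strong maximum principle.
\end{proof}

\begin{lemma}\label{liou}
Assume the Neumann condition for $p$ whenever there is a boundary.

\noindent(a) On a phase spiral, let $p=O(e^{\kappa_0r})$ solve $\M p=\lambda p+\beta$, where $\lambda,\beta$ are complex constants and $\re\lambda\ge0$. Then $p$ is constant.

\noindent(b) On a train or a half-line solution, let $\M p=0$ and $p=O(1+|s|)$. Then $p$ is constant.
\end{lemma}

\begin{proof}
(a) If $\lambda\ne0$, subtract a constant to make $\beta=0$. Then $\M|p|^2\ge2|\nabla p|^2$. By Lemma \ref{PL}, $|p|^2$ attains its maximum, so it is constant and $\nabla p=0$. If $\lambda=0$, the real and imaginary parts of $p$ are subsolutions after a change of sign, and the same argument applies.

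(b) Let $O(s)$ be the oscillation of $p(s,\cdot)$. By Lemma \ref{PL} it equals the oscillation of $p$ to the right of $s$. The parabolic Harnack inequality and periodicity in $t$ give $O(s+1)\le\vartheta O(s)$ with a fixed $\vartheta<1$. Thus $O(s)\le\vartheta^nO(s-n)\to0$.
\end{proof}

\section{Admissible solutions}\label{s3}

Let $U_0=\rho_0(r)e^{i\theta}$ be the vortex solution of $\Delta U_0+(1-|U_0|^2)U_0=0$. Its profile satisfies $\rho_0(0)=0$, $\rho_0'>0$ on $[0,\infty)$, $1-\rho_0=O(r^{-2})$ and $\rho_0'=O(r^{-3})$ \cite{HH}. We use a theorem of Mironescu \cite{Mi}: every entire solution of this equation with $\int(1-|U|^2)^2<\infty$ and degree one at infinity is a translate of $e^{i\alpha}U_0$, for some constant $\alpha$.

We solve (\ref{rot}) in $B_R$, with $U_r=0$ on $\partial B_R$, along a path of problems. First $R=3$, and $G$ is replaced by $(1-\mu)iU+\mu G(U)$, with $\mu$ going from $0$ to $1$. Then $\mu=1$, and $R$ increases from $3$ to $\infty$. The dependence on $\mu$ is suppressed.

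Take $\omega_-\in(0,1)$ and $\Lambda_0$ from Lemma \ref{bounds}, uniformly in $\mu$. Take $k_0$ from Lemma \ref{line}, and put $\omega_+=\bar g+2$. By monotonicity in $t$ and parabolic estimates, line solutions with $\omega_-\le\omega\le\omega_+$ and $|\av{\varphi_s}|\le\Lambda_0$ satisfy $|\varphi_s|\le\Lambda_1$ for some $\Lambda_1$. Fix $K$ and $\Lambda$ with
\[
\rho_0(K)>\tfrac34,\qquad\Lambda=2+\Lambda_0+\Lambda_1+\sup\,(1+|x|)|\nabla U_0| .
\]
The radius $R_1\ge4$ will be chosen in Lemma \ref{inactive}.

\medskip
\noindent{\em Definition:} A solution $(\omega,U)$ is {\em admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\omega_-\le\omega\le\omega_+$ and $|U|\le2$.
\item[(A2)] $U(a)=0$ for some $|a|\le\frac14$, $|U|\ge\frac12$ for $|x-a|\ge K\e$, and $U$ has degree one on $\partial B_1$.
\item[(A3)] $D|\nabla U|\le\Lambda$, where $D(x)=\min\{|x-a|+\e,1\}$.
\item[(A4)] $\av{\partial_r\arg U}\le k_0$ for $r\ge R_1$.
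\end{enumerate}

Write $u(x,t)=U(r,\theta+\omega t)=\rho e^{i\varphi}$ and $v=(1-\rho)/\e^2$. We also put
\[
h=\omega U_\theta-G(U)=\Delta U+\e^{-2}(1-|U|^2)U .
\]
Since $U_\theta=x^\perp\cdot\nabla U$, (A3) gives
\begin{equation}\label{hb}
|U_\theta-a^\perp\cdot\nabla U|\le C,\qquad|h|\le C/D\qquad\mbox{in } B_1 .
\end{equation}

\begin{lemma}\label{est}
Assume (A1)--(A3). Then $|v|\le CD^{-2}$. On unit parabolic cylinders in $r\ge\frac12$, $u$ is bounded in $W^{2,1}_p$ for all finite $p$, up to $\partial B_R$. Away from $\partial B_R$, all derivatives of $v$ and $\varphi$ are bounded there.
\end{lemma}

\begin{proof}
Where $\rho\ge\frac12$,
\begin{align}
\e^2(v_t-\Delta v)+\rho(1+\rho)v&=\rho|\nabla\varphi|^2-G\cdot e^{i\varphi},\label{amp}\\
\varphi_t-\Delta\varphi&=2\nabla\log\rho\cdot\nabla\varphi+\rho^{-1}G\cdot ie^{i\varphi}.\label{pha}
\end{align}
In (\ref{amp}) the right side is bounded, $\rho(1+\rho)\ge\frac34$ and $|v|\le\e^{-2}$. The maximum principle, with a barrier that decays exponentially on the scale $\e$, bounds $v$ on a smaller cylinder. Then $u_t-\Delta u$ is bounded, which gives the $W^{2,1}_p$ estimate.

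The higher estimates follow as in \cite{BBH}. One alternates Schauder estimates for (\ref{pha}) with the maximum principle for the differentiated equation (\ref{amp}), whose coefficient of order zero is $3\rho^2-1\ge1$.

Near $a$, apply the first argument to the stationary form of (\ref{amp}) on discs of radius $|x-a|/2$, for $|x-a|\ge2K\e$. Rescaling gives $|v|\le CD^{-2}$. For $|x-a|\le2K\e$ this bound is trivial.
\end{proof}

\begin{lemma}\label{lim}
Consider a sequence of solutions satisfying (A1)--(A3), with $\e\to0$. Along a subsequence the following hold.

\noindent(a) $U(a+\e x)\to e^{i\alpha}U_0(x)$ in $C^1_{loc}$.

\noindent(b) If $\e\ll\eta\ll1$, then $U(a+\eta x)\to e^{i\alpha}x/|x|$ in $C^1_{loc}(\R^2\setminus\{0\})$, for some constant $\alpha$.

\noindent(c) $|a|\le C/|\log\e|$, and $\int_{B_{1/2}}|e\cdot\nabla U|^2\ge c|\log\e|$ for all unit vectors $e$.

\noindent(d) If $r_n\to\infty$ and $r_n\le R$, then $u(x+(r_n,0),t)\to e^{i\varphi(x_1,t)}$, where $\varphi$ is a line solution.

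\noindent(e) If (A4) holds with a fixed $R_1$, then $U\to e^{i\Phi}$ in $C^1_{loc}$ away from the origin, where $\Phi$ is a phase spiral.
\end{lemma}

\begin{proof}
By Lemma \ref{est}, $|\Delta U|\le CD^{-2}$ in $B_1$. This gives the compactness near $a$. The limit in (a) is an entire solution of degree one with $|1-|U|^2|\le C|x|^{-2}$ that vanishes at the origin. So (a) follows from Mironescu's theorem.

By (\ref{hb}),
\begin{equation}\label{noflux}
\int_{|x-a|=\eta}iU\cdot\partial_nU=\int_{|x-a|<\eta}iU\cdot h=O(\eta).
\end{equation}
The limit in (b) is $e^{i\varphi}$, where $\varphi$ is harmonic on the punctured plane and $|\nabla\varphi|\le\Lambda/|x|$. Thus $x\cdot\nabla\varphi$ is constant, and by (\ref{noflux}) it is zero. This proves (b).

Summing (b) over dyadic annuli gives the second part of (c). For the first part, multiply (\ref{rot}) by $\zeta\,e\cdot\nabla U$, where $e=a^\perp/|a|$. Here and below, $\zeta\ge0$ is a radial cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. After integration by parts, the terms $\Delta U+\e^{-2}(1-|U|^2)U$ contribute only on the support of $\nabla\zeta$, where everything is bounded. By (\ref{hb}) we obtain $\omega|a|\int\zeta|e\cdot\nabla U|^2\le C$.

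For (d), use Lemma \ref{est} and pass to the limit in (\ref{pha}). The limit does not depend on $x_2$, because $u_\theta/r=u_t/(\omega r)\to0$.

In (e), the limit $\Phi=\theta+\psi$ solves (\ref{Phi}) away from the origin. Near the origin $|\nabla\psi|\le C/r$, $\Delta\psi$ is bounded, and the flux vanishes by (\ref{noflux}). So the singularity is removable. If the limiting radius is infinite, the limits of $\Phi$ at infinity are trains, by (A4) and Lemma \ref{line}(a).
\end{proof}

\begin{lemma}\label{inactive}
There is $R_1$ such that, for all small $\e$, every admissible solution satisfies the inequalities in (A1)--(A4) strictly. Moreover $a$ is its only zero, and this zero is nondegenerate.
\end{lemma}

\begin{proof}
{\em Step 1:} We claim that for some $R_1$ and all small $\e$, the bound in (A4) improves to $k_0/2$. Otherwise there are solutions with $R_1=n$, $\e<1/n$ and $\av{\varphi_r}>k_0/2$ at some $r_n\ge n$. Lemma \ref{lim}(d) yields a line solution with $\av{\varphi_s}\le k_0$ for $s\ge0$ and $\av{\varphi_s}\ge k_0/2$ at $s=0$. This contradicts Lemma \ref{line}.

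\medskip
\noindent{\em Step 2:} Fix this $R_1$ and take any admissible sequence with $\e\to0$. By Lemmas \ref{lim}(e) and \ref{bounds}, the limit of $\omega$ lies in $[2\omega_-,\omega_+-1]$. The assertions on $a$ and $|U|$ follow from Lemma \ref{lim}(a),(c) and $|v|\le CD^{-2}$.

It remains to estimate $D|\nabla U|$ along a sequence of points. One of the cases (a), (b), (e), (d) of Lemma \ref{lim} applies. The limit is then at most $\sup(1+|x|)|\nabla U_0|$, $1$, $1+\Lambda_0$ or $\Lambda_1$, respectively. In the last case we use Lemma \ref{line}, and the fact that the train of the limiting frequency is the far field of $\Phi$, so that $k\le\Lambda_0$. All four numbers are less than $\Lambda$.
\end{proof}

\section{Linearization at an admissible solution}\label{s4}

In the linear theory we regard $U$ as a vector in $\R^2$ and write $U^\perp$ for $iU$. Perturbations may be complexified. Let $B_*$ be the disc $|x-a|<K\e$. Every $W\in H^1_{loc}$ is decomposed as
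\[
W=\chi U^\perp+Y ,
\]
where $\chi=W\cdot U^\perp/|U|^2$ outside $B_*$, and $\chi$ is extended harmonically into $B_*$. Outside $B_*$ we have $Y=yU$ with a scalar $y$. Set
\[
\|W\|_{*,\Omega}^2=\int_\Omega|\nabla\chi|^2+|\chi|^2+|\nabla Y|^2+\e^{-2}|Y|^2 ,
\]
and omit $\Omega$ when it is the whole domain. If $\|W\|_{*,B_{R'}}$ is bounded as $\e\to0$, then a subsequence of $W$ converges in $L^2(B_{R'})$ to $\chi\,(e^{i\Phi})^\perp$, with $\chi\in H^1$.

Consider $(\lambda-L)W=H$ outside $B_*$, and view all functions in the laboratory frame, where $\partial_t=\omega\partial_\theta$. The equation becomes
\begin{equation}\label{lin}
\begin{aligned}
(\partial_t+\lambda-\Delta)y+2\e^{-2}\rho^2y&=2\nabla\log\rho\cdot\nabla y-2\nabla\varphi\cdot\nabla\chi+b_{11}y+b_{12}\chi+H_1,\\
(\partial_t+\lambda-\Delta)\chi&=2\nabla\log\rho\cdot\nabla\chi+2\nabla\varphi\cdot\nabla y+b_{21}y+b_{22}\chi+H_2 .
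\end{aligned}
\end{equation}
Here $H=H_1U+H_2U^\perp$, the $b_{ij}$ are bounded, and
\begin{equation}\label{b22}
b_{22}=\rho^{-2}\big(DG(U)U^\perp\cdot U^\perp-G(U)\cdot U\big)=g'(\varphi)+O(|1-\rho|).
\end{equation}
The Neumann condition for $W$ carries over to $y$ and $\chi$.

\begin{lemma}\label{outer}
Let $\e\to0$ as in Lemma \ref{lim}(d), or as in (e) away from the origin. If $\lambda$ is bounded and $W,H$ are locally bounded in $L^2$, then $y\to0$ and a subsequence of $\chi$ converges, locally in $L^2$ and up to a Neumann boundary. The limit solves $(\partial_t+\lambda-\Delta-g'(\varphi))\chi=H_2$, where $H_2$ is the weak limit. In case (d) it does not depend on $x_2$.
\end{lemma}

\begin{proof}
The local energy estimate for (\ref{lin}) bounds $\nabla y$, $\nabla\chi$ and $y/\e$ in $L^2$. The second equation then bounds $\chi_t$ in $L^2(H^{-1})$, so the Aubin-Lions lemma applies. We pass to the limit in that equation, using $\nabla y\rightharpoonup0$. In case (d), each $\chi$ is invariant under a rotation by the angle $\eta/r_n$ combined with a time shift $O(1/r_n)$. In the limit this is the translation by $\eta$ in $x_2$.
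\end{proof}

Near the tip we use the quadratic form
\[
\B(W)=\int|\nabla W|^2-\e^{-2}(1-|U|^2)|W|^2+2\e^{-2}|U\cdot W|^2 .
\]
It suffices to discuss real $W$. For compactly supported $W$, integration by parts gives
\begin{equation}\label{Bid}
\B(W)=\int e(W)-\chi^2\,U\cdot h-2\chi\,h^\perp\cdot Y ,
\end{equation}
where
\[
e(W)=|\nabla Y+U^\perp\nabla\chi|^2-2\sum_j\partial_j\chi\,(\partial_jU^\perp\cdot Y)-\e^{-2}(1-|U|^2)|Y|^2+2\e^{-2}(U\cdot Y)^2 .
\]
Outside $B_*$, for any $\vartheta\in(0,1)$, Lemma \ref{est} and (A3) give
\begin{equation}\label{eout}
e(W)\ge(1-\vartheta)\rho^2(|\nabla\chi|^2+|\nabla y|^2)+(2\rho^4\e^{-2}-C_\vartheta D^{-2})y^2 .
\end{equation}

\noindent{\em Definition:} $W$ is {\em pinned} if its orthogonal projection in $L^2(B_*)$ onto the span of $U^\perp,\partial_1U,\partial_2U$ is a multiple of $U^\perp$.

\medskip
By Lemma \ref{lim}(a), for small $\e$ every $W$ is uniquely of the form $W'+b\cdot\nabla U$, with $W'$ pinned and $b$ a constant vector.

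\begin{lemma}\label{core}
Fix $R'\ge1$. For small $\e$ and pinned $W$, the integral over $B_{R'}$ of the integrand in (\ref{Bid}) is at least
\[
c\|W\|_{*,B_{R'}}^2-C\|W\|_{L^2(B_{R'})}^2 .
\]
\end{lemma}

\begin{proof}
{\em Step 1:} We show that
\begin{equation}\label{coer}
\int_{B_{R'}}e(W)\ge c\int_{B_{R'}}|\nabla\chi|^2+|\nabla Y|^2+\e^{-2}|Y|^2 .
\end{equation}
If not, there is a sequence with $\e\to0$ for which the integral on the right is $1$ and the left side is at most $o(1)$. Both are invariant under the rescaling $x\mapsto(x-a)/\e$, and under the addition of a constant to $\chi$. After these normalizations, $(\chi,Y)$ converges weakly in $H^1_{loc}(\R^2)$, and we may assume $U\to U_0$. The limit is pinned, $\nabla\chi\in L^2$ and $Y\in H^1$.

By (\ref{eout}), there is $K'>2K$ such that $e(W)\ge c(|\nabla\chi|^2+|\nabla Y|^2+|Y|^2)$ outside $B_{K'}$. On bounded sets, the terms of $e(W)$ after the first converge in the integral. Hence the limit has $\int e(W)\le0$. By Lemma \ref{vortex} in the Appendix it is a combination of $U_0^\perp$, $\partial_1U_0$ and $\partial_2U_0$. As it is pinned, $\chi$ is constant and $Y=0$.

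Returning to the sequence, $Y\to0$ in $L^2(B_{K'})$. Therefore $\nabla Y+U^\perp\nabla\chi\to0$ in $L^2(B_{K'})$, and $\nabla\chi,\nabla Y,Y\to0$ in $L^2$ outside $B_{K'}$. On $B_{K'}\setminus B_K$ we have $Y=yU$, so $\nabla\chi\to0$ there. The same follows in $B_K$, where $\chi$ is harmonic. Then $\nabla Y\to0$ as well, which contradicts the normalization.

\medskip
\noindent{\em Step 2:} We have $|h|\le C/D$ on $B_{R'}$, and $1/D$ is bounded in $L^{3/2}(B_{R'})$. Hence $\int\chi^2|h|\le\vartheta\|\chi\|_{H^1}^2+C_\vartheta\|\chi\|_{L^2}^2$. The Hardy inequality with logarithmic weight gives
\begin{equation}\label{hardy}
\|\chi/D\|_{L^2(B_{R'})}\le C|\log\e|\,\|\chi\|_{H^1(B_{R'})},
\end{equation}
so $\int|\chi||h||Y|=o(1)\|W\|_{*,B_{R'}}^2$. Finally $|\chi|\le2|W|$ outside $B_*$, while $\int_{B_*}\chi^2=o(1)\|\chi\|_{H^1}^2$. Combining these with (\ref{coer}) proves the lemma.
\end{proof}

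Differentiating (\ref{rot}) gives
\begin{equation}\label{sym}
LU_\theta=0,\qquad L(b\cdot\nabla U)=\omega\,b^\perp\cdot\nabla U .
\end{equation}
For $Z=\beta U_\theta+b\cdot\nabla U$ put $|Z|_N=|\beta|+|\log\e|^{1/2}|b|$. The next lemma expresses the low mobility of the tip.

\begin{lemma}\label{modes}
For small $\e$ we have $c|Z|_N\le\|Z\|_{L^2(B_1)}\le C|Z|_N$. For $W\in H^2(B_1)$,
\[
\int_{B_1}|W||\nabla U|\le C\|W\|_{*,B_1},\qquad\Big|\int\zeta\,LW\cdot Z\Big|\le C\|W\|_{*,B_1}|Z|_N .
\]
\end{lemma}

\begin{proof}
By (\ref{hb}) and Lemma \ref{lim}(c), $|U_\theta|\le C(1+|a|/D)$ with $|a||\log\e|\le C$. Hence $\|U_\theta\|_{L^2(B_1)}$ and $\int_{B_1}|U_\theta||\nabla U|$ are bounded. Also $\|U_\theta\|_{L^2(B_1)}\ge c$, since $\av{\varphi_\theta}=1$. With Lemma \ref{lim}(c) and (A3) this gives the first claim. The second follows from $|\nabla U|\le C/D$, $H^1\subset L^4$ and $D\ge\e$.

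Next, $W_\theta=\chi_\theta U^\perp+\chi U_\theta^\perp+Y_\theta$, so (\ref{hardy}) gives $\|W_\theta\|_{L^2(B_1)}\le C\|W\|_{*,B_1}$. Apart from $-\omega\partial_\theta$ and the bounded term $DG$, the operator $L$ is symmetric. Therefore
\[
\int\zeta\,LW\cdot Z=\int W\cdot L(\zeta Z)-2\omega\int\zeta\,W_\theta\cdot Z+O\Big(\int\zeta|W||Z|\Big).
\]
By (\ref{sym}) and Lemma \ref{est}, $\|L(\zeta Z)\|_{L^2}\le C|Z|_N$. The last claim follows.
\end{proof}

\section{Existence of a rotating wave}\label{s5}

\begin{lemma}\label{nondeg}
For all small $\e$, uniformly in $R<\infty$ and $\mu$, an admissible solution has the following property. If $LW=\beta U_\theta$ in $B_R$, with $\beta\in\R$ and $W_r=0$ on $\partial B_R$, then $\beta=0$ and $W$ is a multiple of $U_\theta$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $\e\to0$. For real $j\in[3,R]$ let
\[
[W]_j=\min_{c\in\R}\Big(\int_{j-2}^j\int_0^{2\pi}|W-cU_\theta|^2\,d\theta\,dr\Big)^{1/2}.
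\]
Subtract a multiple of $U_\theta$ so that the minimum for $j=3$ is attained at $c=0$. Write $W=W'+b\cdot\nabla U$ with $W'$ pinned, and normalize by
\begin{equation}\label{norm}
|\beta|+\|W'\|_{L^2(B_2)}+\sup_j\,[W]_j=1 .
\end{equation}
The left side is not zero, by unique continuation. The norm of $U_\theta$ in $L^2(dr\,d\theta)$ on each annulus of width one in $r\ge1$ is bounded above and below. So the minimizing constants for $j$ and $j+1$ differ by at most $C$, and $W$ grows at most linearly.

\medskip
\noindent{\em Step 1:} By (\ref{sym}), $LW'=\beta U_\theta-\omega b^\perp\cdot\nabla U$. Let $\zeta_1$ be a radial cutoff supported in $B_2$ and equal to $1$ on $B_{3/2}$. Test the equation with $\zeta_1^2W'$ and with $\zeta\,b^\perp\cdot\nabla U$. Lemmas \ref{core}, \ref{modes} and \ref{lim}(c) give
\[
\|\zeta_1W'\|_*^2\le C+C(1+|b|)\|\zeta_1W'\|_*,\qquad|b|\le C|\log\e|^{-1/2}(1+\|\zeta_1W'\|_*).
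\]
Hence $\|\zeta_1W'\|_*$ is bounded and $b\to0$.

\medskip
\noindent{\em Step 2:} By Step 1 and Lemma \ref{outer}, $W'$ near the origin and $W$ away from it converge locally in $L^2$ to $p\,\Phi_\theta(e^{i\Phi})^\perp$. The limit lies in $H^1$ near the origin in the sense that $p\Phi_\theta\in H^1$, and $\M p=\beta$ away from the origin, where $\beta$ now denotes the limit. A point has zero capacity, so this equation holds everywhere. By parabolic estimates $p$ grows at most linearly. Lemma \ref{liou}(a) shows that $p$ is constant, so $\beta=0$. Our choice at $j=3$ gives $p=0$.

\medskip
\noindent{\em Step 3:} In view of (\ref{norm}), there are now $j_n\to\infty$ with $[W]_{j_n}\ge\frac12$. Subtract the minimizing multiple of $U_\theta$ for $j_n$, and pass to the limit around $r=j_n$. By Lemmas \ref{lim}(d) and \ref{line}, the background is a train or a half-line solution. Apply Lemma \ref{outer} to $W$ and to $U_\theta$. We obtain a nonconstant solution of $\M p=0$ with at most linear growth. This contradicts Lemma \ref{liou}(b).
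\end{proof}

\begin{lemma}\label{exist}
For all small $\e$ there is an admissible solution on $\R^2$.
\end{lemma}

\begin{proof}
For $R=3$ and $\mu=0$, take $\omega=1$ and $U=\rho(r)e^{i\theta}$. Then (\ref{rot}) is the radial Ginzburg-Landau equation with $\rho'(3)=0$. The function $\rho_0(r/\e)$ is a supersolution. For small $\e$,
\[
\rho_0(r/\e)\big(1-\e^2-\e^2(r-1)_+^3\big)
\]
is a subsolution. So there is a solution with $U-U_0(x/\e)=O(\e^2)$. The Laplacian of this difference is bounded, so its gradient is $o(1)$. This solution is admissible.

Fix $\e$ and follow the path of Section \ref{s3}, after rescaling $B_R$ to the unit disc. The set of parameters with $R<\infty$ that carry an admissible solution is closed, by elliptic estimates. To see that it is open, supplement the linearization in $(U,\omega)$ by the condition $\int W\cdot U_\theta=0$. The resulting operator is Fredholm of index zero, and it is injective by Lemma \ref{nondeg}. The implicit function theorem continues the solution, and Lemma \ref{inactive} keeps it admissible.

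Thus there is an admissible solution for every finite $R$. Let $R\to\infty$; the conditions (A1)--(A4) pass to the limit.
\end{proof}

From now on, $(\omega,U)$ is this solution. By Lemmas \ref{lim} and \ref{bounds}, $\omega\to\omega_*$ as $\e\to0$. Let $P$ be the train with parameters $(\omega_*,k_*)$, and let $\kappa_0$ be its constant from Lemma \ref{weight}. By Lemmas \ref{lim}(d) and \ref{line}(a), all limits with $\e\to0$ and $r\to\infty$ are translates of $e^{iP}$. By Lemma \ref{est}, the convergence holds with all derivatives.

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s6}

For fixed $\e$, let ${\cal V}_\e$ be the set of local limits of $u(x+(r_n,0),t)$ with $r_n\to\infty$. Its elements $V(s,t)$ are time-periodic solutions of (\ref{RD}) in one space dimension. They obey the bounds of Lemma \ref{est}, and as $\e\to0$ they converge to translates of $e^{iP}$.

\begin{lemma}\label{far}
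For small $\e$, every $V\in{\cal V}_\e$ is a wave train $U_\infty(\omega t-ks)$. As $\e\to0$, $k\to k_*$ and $U_\infty\to e^{iP}$ modulo translations.
\end{lemma}

\begin{proof}
The functions $V_s$ and $V_t$ are bounded solutions of the linearized equation. Define $[V_s]_j$ for $j\in\R$ as in Lemma \ref{nondeg}, with $s$, $\omega t$ and $V_t/\omega$ in place of $r$, $\theta$ and $U_\theta$. Suppose that $\sup_j[V_s]_j>0$ along a sequence $\e\to0$. Divide $V_s$ by this supremum and repeat Step 3 of that lemma. This produces a nonconstant solution of $\M p=0$ on the train with at most linear growth, a contradiction. Hence $V_s$ is a constant multiple of $V_t$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
We prove the assertions for every wave train in Lemma \ref{far}. In the variables $(y,\chi)$, the operator $\A_\nu$ is given by (\ref{lin}), with $\nabla$ replaced by $\nu-k\partial_\xi$ and $\partial_t$ by $\omega\partial_\xi$. Let $|\nu|\le k_*$. The term $2\e^{-2}\rho^2y$ has a favorable sign, and the other coefficients are bounded. So the numerical ranges lie in a fixed sector, and the spectrum in $\re\lambda\ge-1$ stays in a bounded set.

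For large real $\lambda_0$, the resolvent $(\lambda_0-\A_\nu)^{-1}$ is uniformly bounded from $L^2$ to $H^1$, and its $y$-component is $O(\e)$ in $L^2$. By compactness of $H^1\subset L^2$, it converges in norm, uniformly in $\nu$, to the resolvent of
\[
\A^0_\nu=(\nu-k_*\partial_\xi)^2-\omega_*\partial_\xi+g'(P)
\]
acting on the $\chi$-component. Hence eigenvalues in bounded sets converge, with their multiplicities.

Let $pP'$ be an eigenfunction of $\A^0_{i\ell}$, where $|\ell|\le k_*/2$. From (\ref{defM}) and $\av{m\,\M|p|^2}=0$ we obtain
\[
\re\lambda\,\av{m|p|^2}=-\av{m|(i\ell-k_*\partial_\xi)p|^2}\le-c\ell^2\av{m|p|^2}.
\]
Thus the only eigenvalue with $\re\lambda\ge0$ is the simple eigenvalue $0$ at $\ell=0$. Its continuation $\lambda^0(\nu)$ has first derivative $-c_g^0<0$ at $\nu=0$. The inequality above shows that its second derivative is positive.

For small $\e$, the corresponding eigenvalue $\lambda(\nu)$ of $\A_\nu$ is analytic in a fixed disc and real for real $\nu$. It vanishes at $\nu=0$, because $\A_0U_\infty'=0$. It converges to $\lambda^0$ with all derivatives. Hence $c_g=-\lambda'(0)>0$, and $\re\lambda(i\ell)\le-c\ell^2$ for small $\ell$. All the remaining spectrum stays uniformly to the left of the imaginary axis. \hfill$\Box$

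\medskip
\noindent{\bf Proof of Theorem \ref{T1}.}
Since $0$ is a simple eigenvalue of $\A_0$, the solutions of (\ref{wt}) near $U_\infty$ form, modulo translations, a curve parametrized by $k$. Let $U^*$ be the adjoint null function with $\av{U^*\cdot U_\infty'}=1$. Differentiating (\ref{wt}) in $k$ and the eigenvalue problem in $\nu$ gives
\[
d\omega/dk=2k\av{U^*\cdot U_\infty''}=c_g\ne0 .
\]
So the wave trains in ${\cal V}_\e$, which all have the frequency $\omega$, are isolated modulo translations.

The set of limit points of $r\mapsto(U(r,\cdot),U_r(r,\cdot))$ in $C^1(S^1)^2$, as $r\to\infty$, is compact and connected. It therefore consists of translates of a single pair $(U_\infty,-kU_\infty')$. Normalize $U_\infty$ by $\av{\arg U_\infty-\xi}=0$ and put $\alpha(r)=\av{\arg U(r,\cdot)-\theta}$. The asserted limits as $r\to\infty$ follow. The statements on the zero of $U$ are contained in Lemmas \ref{lim}(c) and \ref{inactive}. \hfill$\Box$

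\section{Proof of Theorem \ref{T3}}\label{s7}

Fix $\kappa\in(0,\kappa_0]$. Let $\zeta_2$ be a smooth radial function that vanishes on $B_2$ and equals $1$ outside $B_3$. Put
\[
w=\zeta_2\big(-\kappa r+w_1(P^{-1}(\varphi))\big),\qquad\varphi=\arg U .
\]
Then $w+\kappa r$, $\nabla w$, $\Delta w$ and $w_\theta$ are bounded uniformly in $\e$. We equip $X_\kappa$ with the equivalent scalar product
\[
(W_1,W_2)=\int e^{2w}\,W_1\cdot\overline{W_2}
\]
and its norm $\|\cdot\|$.

After conjugation by a smooth radial weight, $L$ differs from the normal operator $\Delta-\omega\partial_\theta$ on $L^2$ by first order terms with bounded coefficients. So $L$ generates a $C_0$-semigroup on $X_\kappa$. Its domain consists of the $W$ with $W,\nabla W,\nabla^2W,W_\theta\in X_\kappa$, and $C_0^\infty$ is a core. For $V=e^wW$,
\begin{equation}\label{Q}
-\re(LW,W)=Q(V):=\B(V)-\re\int DG(U)V\cdot\overline V-\int(|\nabla w|^2+\omega w_\theta)|V|^2 .
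\end{equation}
Since $w=0$ on $B_2$, $V$ is pinned whenever $W$ is.

\begin{lemma}\label{gard}
There is $R_2$ such that, for small $\e$ and pinned $V\in H^1(\R^2)$,
\[
Q(V)\ge c\|V\|_*^2-C\|V\|_{L^2(B_{R_2})}^2 .
\]
\end{lemma}

\begin{proof}
We may take $V$ real, with components $\chi$ and $Y$. Let $q=g'(\varphi)+|\nabla w|^2+\omega w_\theta$, and let $z$ be the function of Lemma \ref{weight}(b), evaluated at $P^{-1}(\varphi)$. By the last paragraph of Section \ref{s5}, there is $R_2\ge3$ such that $-\Delta z-qz\ge\frac12c_\kappa z$ for $r\ge R_2$ and small $\e$. Multiplying by $\chi^2/z$ and integrating gives
\begin{equation}\label{pic}
\int_{r>R_2}|\nabla\chi|^2-q\chi^2\ge\frac{c_\kappa}2\int_{r>R_2}\chi^2-C\int_{r=R_2}\chi^2 .
\end{equation}

Insert (\ref{Bid}) into (\ref{Q}). For $r\ge R_2$ we have $1-\rho=O(\e^2)$, $\rho_\theta=O(\e^2)$ and $|h|\le C$. By (\ref{b22}),
\[
U\cdot h+DG(U)U^\perp\cdot U^\perp=g'(\varphi)+O(\e^2).
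\]
Together with (\ref{eout}), this shows that for any small $\vartheta>0$ and all small $\e$ the integrand of $Q$ in $r\ge R_2$ is at least
\[
(1-2\vartheta)|\nabla\chi|^2-(q+\vartheta)\chi^2+c\,(|\nabla Y|^2+\e^{-2}|Y|^2).
\]
Since $q$ is bounded, (\ref{pic}) with a small fixed $\vartheta$ bounds the integral of this expression from below by $c\|V\|_{*,\{r>R_2\}}^2-C\int_{r=R_2}\chi^2$. On $B_{R_2}$ we apply Lemma \ref{core}. The boundary term is absorbed by the trace inequality in $B_{R_2}\setminus B_1$.
\end{proof}

By (\ref{sym}), $N$ is invariant under $L$, with the eigenvalues $0$ and $\pm i\omega$. Lemmas \ref{est} and \ref{modes} show that $\|Z\|$ is comparable to $|Z|_N$ on $N$. Moreover, for $W$ in the domain of $L$ and $Z\in N$,
\begin{equation}\label{cross}
|(W,\partial_jU)|\le C\|e^wW\|_*,\qquad|(LW,Z)|\le C\|e^wW\|_*\|Z\| .
\end{equation}
Indeed, split each integral by the cutoff $\zeta$. The inner parts are estimated in Lemma \ref{modes}. In the outer part of $(LW,Z)$, move $L$ onto $e^{2w}(1-\zeta)Z$ and use (\ref{sym}) and the bounds on $w$, $\nabla Z$ and $Z_\theta$.

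\begin{lemma}\label{res}
There is $C_0$ such that, for small $\e$, $\re\lambda\ge0$ and $W\perp N$ in the domain of $L$,
\[
\|W\|\le C_0\,{\rm dist}\big((\lambda-L)W,\,N\big).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\e\to0$, $\re\lambda\ge0$, $W\perp N$, $\|W\|=1$ and
\begin{equation}\label{eq}
(\lambda-L)W=H+Z,\qquad Z=\beta U_\theta+b'\cdot\nabla U,\qquad H\perp N,\qquad\|H\|\to0 .
\end{equation}
Write $W=W'+b\cdot\nabla U$ with $W'$ pinned, and let $V=e^wW'$.

\medskip
\noindent{\em Step 1:} From $(W,b\cdot\nabla U)=0$ and (\ref{cross}) we get $|b|\le C\|V\|_*/|\log\e|$. Hence
\begin{equation}\label{small}
\|W-W'\|\le C|\log\e|^{-1/2}\|V\|_* .
\end{equation}
Take the scalar product of (\ref{eq}) with $W$. Since $L(W-W')\in N$ is orthogonal to $W$,
\[
\re\lambda+Q(V)=\re(H,W)+\re(LW',W-W')\le o(1)(1+\|V\|_*^2),
\]
by (\ref{cross}) and (\ref{small}). Lemma \ref{gard} now gives
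\[
\|V\|_*^2\le C\|V\|_{L^2(B_{R_2})}^2+o(1).
\]
By (\ref{small}), $\|V\|_{L^2}=1+o(1)\|V\|_*$. It follows that $\|V\|_*$ is bounded, $\|W-W'\|\to0$, and $\|V\|_{L^2(B_{R_2})}\ge c$. Thus $W$ converges in $L^2_{loc}(\R^2)$ to $p\,\Phi_\theta(e^{i\Phi})^\perp$, where $p\not\equiv0$, $p\Phi_\theta\in H^1_{loc}$ and $e^{-\kappa r}p\in L^2$.

\medskip
\noindent{\em Step 2:} The scalar product of (\ref{eq}) with $Z$ gives $\|Z\|^2=-(LW,Z)$. By (\ref{cross}), (\ref{sym}) and (\ref{small}), $\|Z\|\le C$. So $\beta$ is bounded and $b'\to0$, regardless of the size of $\lambda$.

Test the second equation of (\ref{lin}) with a smooth function of compact support away from the origin. All terms other than $\lambda\chi$ stay bounded. Since $p\not\equiv0$, $\lambda$ is bounded. In the limit $\M p=\lambda p-\beta$, first away from the origin and then everywhere, as a point has zero capacity. Parabolic estimates give $p=O(e^{\kappa r})$. By Lemma \ref{liou}(a), $p$ is constant.

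\medskip
\noindent{\em Step 3:} By (\ref{hb}) and Lemma \ref{lim}(c), $U_\theta$ is the sum of a uniformly bounded function and a function that tends to $0$ in $L^2$. So $U_\theta\to\Phi_\theta(e^{i\Phi})^\perp$ in $X_\kappa$. Passing to the limit in $(W,U_\theta)=0$ gives $p\int e^{2w}\Phi_\theta^2=0$, with the limiting weight $w$. Hence $p=0$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
The semigroup $e^{tL}$ induces a $C_0$-semigroup on the Hilbert space $X_\kappa/N$. Call its generator $\tilde L$. Lemma \ref{res} says that $\|(\lambda-\tilde L)^{-1}\|\le C_0$ at every point of the resolvent set with $\re\lambda\ge0$. This set contains all large real $\lambda$. By the uniform bound it contains the whole closed half-plane. A Neumann series extends the bound, with the constant $2C_0$, to $\re\lambda\ge-\delta$, where $\delta=1/(2C_0)$.

By the Gearhart-Pr\"uss theorem \cite{Pr}, a $C_0$-semigroup on a Hilbert space whose resolvent is uniformly bounded in $\re\lambda\ge-\delta$ is $O(e^{-\delta t})$. So the quotient semigroup decays at this rate. The spectrum of $L$ in $\re\lambda>-\delta$ is that of its restriction to $N$, with the same multiplicities. Finally, the quotient map is an isomorphism from $\ker\Pi$ onto $X_\kappa/N$ that intertwines the two semigroups. This gives the decay estimate. \hfill$\Box$

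\section{Appendix}

The next lemma is essentially contained in \cite{DFK}. We prove it in the form needed in Lemma \ref{core}.

\begin{lemma}\label{vortex}
Let $\e=1$, $U=U_0$ and $W=\chi U_0^\perp+Y$, where $\nabla\chi\in L^2(\R^2)$ and $Y\in H^1(\R^2)$. If $\int e(W)\le0$, then $W$ is a linear combination of $U_0^\perp$, $\partial_1U_0$ and $\partial_2U_0$.
\end{lemma}

\begin{proof}
First let $\chi,Y\in C_0^\infty(\R^2\setminus\{0\})$, and write $W=\psi_1U_0+\psi_2U_0^\perp$. Since $h=0$,
\[
\int e(W)=\B(W)=\int\rho_0^2\Big(|\nabla\psi_1|^2+|\nabla\psi_2|^2+2\rho_0^2\psi_1^2+\frac4{r^2}\psi_1\partial_\theta\psi_2\Big).
\]
This form splits into Fourier modes $(\psi_1,\psi_2)=(A\cos n\theta,-B\sin n\theta)$ and $(A\sin n\theta,B\cos n\theta)$. Each contributes a positive multiple of
\[
I_n=\int_0^\infty\Big(A'^2+B'^2+\frac{n^2(A^2+B^2)-4nAB}{r^2}+2\rho_0^2A^2\Big)\rho_0^2\,r\,dr .
\]
For $n=0$ and for $n\ge2$ the integrand is nonnegative. For $n=1$, the positive pair $(A_0,B_0)=(\rho_0'/\rho_0,1/r)$ comes from $\partial_1U_0$ and solves the Euler-Lagrange equations of $I_1$. Substituting $A=A_0\tilde A$ and $B=B_0\tilde B$ gives
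\[
I_1=\int_0^\infty\Big(A_0^2\tilde A'^2+B_0^2\tilde B'^2+\frac{2A_0B_0}{r^2}(\tilde A-\tilde B)^2\Big)\rho_0^2\,r\,dr .
\]

A general pair $(\chi,Y)$ can be approximated by pairs of this kind in the seminorm $\|\nabla\chi\|_{L^2}+\|Y\|_{H^1}$, using truncation and logarithmic cutoffs at $0$ and at $\infty$. The form $\int e(W)$ is continuous in this seminorm, and the nonnegative integrands above do not change when a constant is added to $\chi$. By Fatou's lemma, $\int e(W)\le0$ forces all of them to vanish. Hence the modes with $n\ge2$ are zero, the mode $n=0$ is a multiple of $U_0^\perp$, and the modes with $n=1$ are multiples of $\partial_1U_0$ and $\partial_2U_0$.
\end{proof}

\end{document}
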